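\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\fX}{\mathfrak X}
\newcommand{\fU}{\mathfrak U}
\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sK}{\mathscr K}
\newcommand{\sL}{\mathscr L}
\newcommand{\sN}{\mathscr N}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Gc}{R\Gamma_c}
\newcommand{\ot}{\otimes}
\newcommand{\dr}{\mathrm d}
\newcommand{\cc}{\mathrm{CC}}
\newcommand{\SSp}{\mathrm{SS}}
\newcommand{\spe}{\mathrm{sp}}
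\newcommand{\limo}{\mathrm{lim}_0}
\newcommand{\limi}{\mathrm{lim}_\infty}
\DeclareMathOperator{\spa}{Spa}
\DeclareMathOperator{\dimtot}{dimtot}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Ramification and characteristic cycles of nearby cycles in any relative dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the formula of Deligne and Kato from relative curves to smooth schemes of any relative dimension over a trait, in equal and in mixed characteristic. The characteristic cycle of the nearby cycles of a constructible complex is obtained from that of the generic fiber through finitely many cycles of the cotangent bundle, whose dominant components are graphs of refined Swan conductors. For a locally constant sheaf, this gives a Milnor formula at the isolated zeros of these forms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

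\subsection{}\label{setting}
Let $k$ be an algebraically closed field of characteristic $p>0$ and $\Lambda=\overline{\mathbb F}_\ell$, with $\ell\ne p$. Let $\fX$ be a smooth separated scheme of finite type and of relative dimension $d$ over a henselian trait with residue field $k$. We denote by $X$ its special fiber, which we assume connected. Let $\sF$ be a bounded constructible complex of $\Lambda$-modules on the geometric generic fiber, and $\Psi\sF$ its nearby cycles complex on $X$. By Beilinson \cite{be} and Saito \cite{sa1}, both $\sF$ and $\Psi\sF$ have a characteristic cycle. The first one specializes to a cycle $\spe\,\cc(\sF)$ on $T^*X$. Over a complex disc, $\spe\,\cc(\sF)$ and $\cc(\Psi\sF)$ are equal \cite{gi}. Here they differ, because $\sF$ may be wildly ramified along $X$. We study the problem of computing their difference.

\subsection{}
For $d=1$, the answer is the Deligne-Kato formula. Deligne treated sheaves that are unramified at the generic point of $X$ (\cite{la1} 5.1.1), and Kato treated the general case \cite{ka1,ka2}. Hu \cite{hu} showed that Kato's correction term is the order of the product of the refined Swan conductors of Abbes and Saito.

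For $d>1$, the results we know concern other invariants. In equal characteristic, Saito computes the total dimension of vanishing cycles, which includes the Swan conductor of the inertia action, from the characteristic cycle on the total space \cite{sa1,sa2}; see also \cite{sxy}. Hu and Teyssier bound the slopes of this action \cite{ht}. To our knowledge, the Deligne-Kato formula had not been extended to $d>1$.

\subsection{}\label{intro sigma}
We extend scalars to a complete algebraically closed valued field $C$ with residue field $k$ and value group $\R$; this does not change $\Psi\sF$. We fix a homomorphism $r\mapsto\pi^r$ from $\R$ to $C^\times$ which is a section of the valuation. The analytic affine line over $C$ carries an additive sheaf $\sL$ of rank one (\ref{L}). We denote by $\sL(g)$ its pull-back by a function $g$.

Let $x$ be a point of the generic fiber, over an extension of $C$, that reduces to the generic point of $X$. On the residue polydisc of $x$, each cohomology sheaf of $\sF$ is a direct sum of parts of slopes $r\geqslant0$. For $r>0$, the part of slope $r$ restricts, on the closed polydisc of radius $|\pi^r|$ around $x$, to a sum of sheaves $\sL(\pi^{-r}\omega\cdot h)$, where $h$ is the coordinate centered at $x$ and the $\omega$'s are non-zero differential forms at the geometric generic point of $X$ (\ref{structure}). This is the construction of the refined Swan conductor \cite{as1,as2,sa3}, performed relatively to the base. The closures of the graphs of the $\omega$'s form a cycle on $T^*X$. Taking alternating sums, we obtain a cycle $\Sigma_r(\sF)$, and we denote by $n_r(\sF)$ the rank of the part of slope $r$.

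Cycles have rational coefficients. For a $d$-cycle $Z$ on $T^*X$, we denote by $\limo Z$ and $\limi Z$ the limits of its dilates $\lambda Z$ when $\lambda$ tends to $0$ and to $\infty$.

\begin{theorem}\label{main}
\begin{itemize}
\item[(i)] For every real number $r>0$, there is a unique $d$-cycle $\cc_r(\sF)$ on $T^*X$ with the following property. Its support is contained in a closed subset $S$ of dimension $\leqslant d$ such that
\begin{equation}\label{milnor}
\chi\big(\Psi_x(\sF\ot\sL(-\pi^{-r}g))\big)=(\cc_r(\sF),\dr\bar g)_x
\end{equation}
for every function $g$ on an open subscheme of $\fX$ and every isolated point $x$ of $(\dr\bar g)^{-1}(S)$. This cycle is effective if $\sF$ is perverse.
\item[(ii)] The part of $\cc_r(\sF)$ whose components dominate $X$ is
\begin{equation*}
(-1)^d\Big(\Sigma_r(\sF)+\sum_{0\leqslant r'<r}n_{r'}(\sF)\,[T^*_XX]\Big).
\end{equation*}
\item[(iii)] For every $r>0$ and every sufficiently small $\varepsilon>0$, we have
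\begin{equation*}
\cc_{r+\varepsilon}(\sF)=\limo\cc_r(\sF),\qquad \cc_{r-\varepsilon}(\sF)=\limi\cc_r(\sF).
\end{equation*}
\item[(iv)] We have $\cc_r(\sF)=\cc(\Psi\sF)$ for small $r$, and $\cc_r(\sF)=\spe\,\cc(\sF)$ for large $r$.
\end{itemize}
\end{theorem}

\subsection{}
It follows that (\ref{formula})
\begin{equation}\label{formula intro}
\cc(\Psi\sF)=\spe\,\cc(\sF)+\sum_{r>0}(\limi-\limo)\,\cc_r(\sF),
\end{equation}
where the sum is finite. Conical components do not contribute. For $d=1$, one can therefore replace $\cc_r(\sF)$ by $-\Sigma_r(\sF)$, and one finds the Deligne-Kato formula (\ref{curves}). For $d\geqslant2$, if $\sF$ is a locally constant sheaf and $x$ is an isolated zero of the forms $\omega$, we obtain (\ref{isolated})
\begin{equation}\label{isolated intro}
\sum_i(-1)^i\dim\Psi^i_x(\sF)=n_0(\sF)+(-1)^d\sum_{r>0}(\Sigma_r(\sF),T^*_XX)_x .
\end{equation}
In general, $\cc_r(\sF)$ also has non-conical components which do not dominate $X$. They are determined by \eqref{milnor}, and not by the cycles $\Sigma_r(\sF)$. This cannot be avoided (\ref{example}).

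\subsection{}
The support of $\cc_r(\sF)$ is controlled by a sheaf-theoretic version of the $p$-adic wave front set \cite{he}, defined with Ramero's Fourier kernel \cite{ra}. The main step is to bound its dimension by $d$. For this, we apply the theory of refined Swan conductors to a partial Fourier transform of $\sF$. The passage from a continuity statement to a cycle satisfying a Milnor formula follows Deligne and Saito (\cite{sa1} \S5). As in \cite{ka1}, the jumps are read on valuations of rank two. The family $\cc_r(\sF)$ is analogous to Laurent's microcharacteristic varieties of a $\mathscr D$-module \cite{lt}.

\subsection{}
We fix notation in \S2 and prove four lemmas on polydiscs in \S3. The cycles $\Sigma_r(\sF)$ are defined in \S4. The dimension bound is proved in \S5, and $\cc_r(\sF)$ is constructed in \S6. We determine its dependence on $r$ in \S7, and deduce the formulas for nearby cycles in \S8.

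\section{Notation}

\subsection{}
Let $C$ and $\pi^r$ be as in \ref{intro sigma}, and $\cO$ the valuation ring of $C$. From now on, $\fX$ is any smooth separated $\cO$-scheme of finite presentation and of relative dimension $d$, with connected special fiber $X$, and $\sF\in D^b_c(\fX_C,\Lambda)$. We use the \'etale cohomology of adic spaces \cite{hub,sc}, and we omit Tate twists.

An {\em extension} $C'$ of $C$ is assumed to be complete, of rank one and algebraically closed. We denote by $\cO'$, $\m'$ and $k'$ its valuation ring, maximal ideal and residue field. A {\em geometric point} is a space $\spa(C',C'^+)$, where $C'^+\subseteq\cO'$ is an open valuation subring containing $\cO$. Then $V=C'^+/\m'$ is a valuation ring of $k'$, whose residue field is denoted by $\kappa$. A bar always denotes reduction modulo $\m'$.

For a space $Y$ over $\spa(C',C'^+)$, the complex $\Gc(Y,\sK)$ is the stalk of the direct image with compact support at the closed point. It vanishes if the stalks of $\sK$ above this point vanish. Geometric points of $Y$ are always taken above it. For a locally closed subset $T$ of $Y$, we put $\Gc(T,\sK)=\Gc(Y,\Lambda_T\ot\sK)$, and we denote its Euler characteristic by $\chi_c(T,\sK)$.

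\subsection{}
We denote by $B(\rho)$ the closed disc of radius $\rho$, and we put $B=B(1)$ and $D=\bigcup_{\rho<1}B(\rho)$. A {\em chart} is an affine open subscheme $\fU$ of $\fX$ with an \'etale morphism $t:\fU\to\A^d_{\cO}$. It gives an identification $T^*\fU_k=\fU_k\times\A^d$. Let $U$ be the adic generic fiber of the completion of $\fU$. Since $t$ is \'etale, the translations by $D^d$ lift uniquely to $U$.

Let $x\in\fU(C'^+)$. The orbit $x+D^d$ is the open polydisc formed by the points of reduction $\bar x$. It is contained in the closed subset $E_x$ defined by the inequalities $|f-f(x)|<1$, where $f$ runs over a finite set of generators of $\Gamma(\fU,\cO_{\fU})$. The complement of $E_x$ is quasi-compact.

\subsection{}\label{facts}
We will use the following facts.
\begin{itemize}
\item[(a)] The analytification of a universally locally acyclic constructible complex is universally locally acyclic in the sense of (\cite{fs} IV.2.1). Indeed, both notions amount to the existence of an adjoint in a $2$-category defined by tensor products, pull-backs and direct images with compact support (\cite{hs} 3.2, 4.4, \cite{fs} IV.2.23), and analytification commutes with these operations. This applies to $\sF$ over $C$. The analytic property is stable by base change, by restriction to open subspaces and by tensoring with local systems. It implies that the complex is overconvergent and that, for a quasi-compact structure morphism $f$, its image by $Rf_!$ is perfect-constructible.

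In particular, let $P$ be a quasi-compact separated space of finite type over $C$, $T$ a quasi-compact open subset of $U\times P$ or the complement of one, and $\sK$ the tensor product of $\sF$ with a local system on $U\times P$. Then the dimensions of the cohomology groups of $\Gc(T_z,\sK)$ are constructible functions of $z\in P$.
\item[(b)] The constructible topology of such a space $P$ is compact, and every non-empty constructible subset contains a $C$-point (\cite{hub0} \S4).
\item[(c)] If $\sK$ is overconvergent, $\Gc(x+D^d,\sK)$ is unchanged when $C'^+$ is replaced by $\cO'$, because $D^d$ is partially proper (\cite{hub} 8.2).
\item[(d)] Let $\sK$ be a constructible complex on $\fU_{C'}$. The restriction $\Psi\sK$ to $\fU_\kappa$ of its direct image on $\fU_{C'^+}$ is constructible and commutes with extensions of the valuation ring. It is perverse if $\sK$ is (\cite{hs} \S4, \S6). We have $\Gc(U,\sK)=\Gc(\fU_\kappa,\Psi\sK)$, and $\Gc(E_x,\sK)$ is the stalk of $\Psi\sK$ at the closed point of $x$ (\cite{hub} 3.5.13, 5.7.8).
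\end{itemize}

\subsection{}
Let $V$ be a valuation ring with algebraically closed fraction field, $\mathfrak Y$ a smooth $V$-scheme of relative dimension $d$, and $Z$ a $d$-cycle on the generic fiber of $T^*(\mathfrak Y/V)$. Taking closed fibers of schematic closures defines a $d$-cycle $\spe Z$. We define in the same way the specialization of a closed subset, which does not increase the dimension. Let $g$ be a function on $\mathfrak Y$, and $x$ a closed point of the closed fiber at which $\dr g$ meets the specialization of the support of $Z$ in at most an isolated point. The conservation of number reads
\begin{equation}\label{conservation}
(\spe Z,\dr g)_x=\sum_y(Z,\dr g)_y ,
\end{equation}
where $y$ runs over the $V$-points through $x$. It holds because the part at $x$ of the Koszul complex that computes the intersection is a perfect complex over the henselian ring $V$.

\begin{lemma}\label{test}
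Let $S\subseteq T^*\fU_k$ be a closed subset of dimension $\leqslant d$. Let $P$ be the affine space over $\cO$ of linear combinations $g_z$ of finitely many functions on $\fU$, which include the monomials of degree $\leqslant3$ in a set of generators. For an irreducible component $S_i$ of $S$, put $Z_i=\{(x,z)\in\fU_k\times P_k\;;\;\dr\bar g_z(x)\in S_i\}$. Then $Z_i$ is irreducible. It is dominant and generically finite over $P_k$ if $\dim S_i=d$, and it is not dominant otherwise.
\end{lemma}

\begin{proof}
For two distinct points $x,x'$, the map $z\mapsto(\dr\bar g_z(x),\dr\bar g_z(x'))$ is surjective. Hence $Z_i$ is an affine bundle over $S_i$, of dimension $\dim P_k+\dim S_i-d$, and the complement of the diagonal in $Z_i\times_{P_k}Z_i$ has dimension $\leqslant\dim P_k$. If $\dim S_i=d$, the generic fiber of $Z_i$ over its image is therefore finite.
\end{proof}

Thus, for each $d$-dimensional component $S_i$, there exist $g$ and an isolated point $x$ of $(\dr\bar g)^{-1}(S)$ such that $\dr\bar g(x)$ lies on $S_i$ and on no other component. We call $(g,x)$ a {\em test pair} for $S$. A $d$-cycle supported on $S$ is determined by its intersection numbers with finitely many test pairs.

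\section{Cohomology of polydiscs}

\subsection{}\label{L}
If $C$ has characteristic $p$, let $\sL$ be a non-trivial Artin-Schreier sheaf on $\A^1$. If $C$ has characteristic $0$, the logarithm is a $\mu_{p^\infty}$-torsor over the analytic affine line. Following \cite{ra}, we push it out by an injective character $\mu_{p^\infty}\to\Lambda^\times$, and we denote by $\sL$ the pull-back of the resulting sheaf by $s\mapsto\varpi s$, where $\varpi=\zeta_p-1$. In both cases, $\sL(f+g)\simeq\sL(f)\ot\sL(g)$.

On $B$, the sheaf $\sL$ comes from a local system on a Zariski neighborhood of the special fiber of $\A^1_{\cO}$, whose restriction to $\A^1_k$ is a non-trivial Artin-Schreier sheaf $\sL_\psi$. In characteristic $0$, it is given by the equation $(1+\varpi T)^p=1+p\varpi s$. In particular, $\sL$ is constant on $D$. On any closed disc, $\sL$ is the restriction of an algebraic sheaf. In characteristic $0$, take the $p^m$-th roots of a truncation of $\exp(p^m\varpi s)$, for $m$ large. This gives a meaning to the left hand side of \eqref{milnor}, which does not depend on choices by \ref{facts}(d).

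In the next three lemmas, the base is a geometric point.

\begin{lemma}\label{fubini}
Let a closed polydisc $H$ act on a space $Y$, and let $\sK$ be a complex on $Y$. If $\Gc(y+H,\sK)=0$ for every geometric point $y$ of $Y$, then $\Gc(Y,\sK)=0$.
\end{lemma}

\begin{proof}
Let $\alpha:H\times Y\to Y$ be the action. Projecting to $Y$, we get $\Gc(H\times Y,\alpha^*\sK)=0$. The automorphism $(h,y)\mapsto(h,y+h)$ identifies this complex with $\Gc(H,\Lambda)\ot\Gc(Y,\sK)$, and $\Gc(H,\Lambda)\ne0$.
\end{proof}

\begin{lemma}\label{disc}
For $a\in C'$, the complex $\Gc(B,\sL(as))$ is $\Lambda[-2]$ if $a$ belongs to the maximal ideal of $C'^+$, and it is zero otherwise.
\end{lemma}

\begin{proof}
If $a\in C'^+$, it is the cohomology of $\sL_\psi(as)$ on $\A^1_\kappa$ by \ref{facts}(d). Otherwise, apply \ref{fubini} to the subdisc $|as|\leqslant1$.
\end{proof}

\begin{lemma}\label{inversion}
Let $\sK$ be a complex on $\A^d$, with coordinates $t$, and let $\rho>0$. Assume that $\Gc(\A^d,\sK\ot\sL(-\eta\cdot t))=0$ for every geometric point $\eta$ of $B(1/\rho)^d$. Then $\Gc(x+B(\rho)^d,\sK)=0$ for every $x\in\A^d(C')$.
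\end{lemma}

\begin{proof}
Put $H=B(\rho)^d$. Consider $\sK(t)\ot\sL(\eta\cdot(u-t))$ on the space of triples $(u,\eta,t)\in(x+H)\times B(1/\rho)^d\times\A^d$. Taking first the cohomology in $t$, we see that its $\Gc$ vanishes. We now put $h=u-t$ and take first the cohomology in $\eta$. This replaces $\sL(\eta\cdot h)$ by a complex $\mathscr E$ in the variable $h$, which vanishes outside $H$ by \ref{disc}. For $h\in H$, the conditions $u\in x+H$ and $t\in x+H$ are equivalent. Hence
\begin{equation*}
\Gc(H,\mathscr E)\ot\Gc(x+H,\sK)=0.
\end{equation*}
After rescaling, the first factor is $\Gc(\A^{2d}_\kappa,\sL_\psi(\eta\cdot h))$, which has dimension one.
\end{proof}

\begin{lemma}\label{riemann}
Let $Q$ be a quasi-compact separated space of finite type over $C$, $H$ a closed disc with coordinate $s$, and $\sN$ a perfect-constructible complex on $Q\times H$. If $|c|$ is large enough, then $\Gc(H,\sN_q\ot\sL(cs))=0$ for all geometric points $q$ of $Q$.
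\end{lemma}

\begin{proof}
Pull back $\sN$ to $Q\times H\times B(\rho)$, by the projection and by the addition. The two complexes are isomorphic on $Q\times H\times\{0\}$, which is the limit of these diamonds as $\rho\to0$. Being perfect-constructible, they are isomorphic for some $\rho>0$ (\cite{sc} \S20). Thus $\sN_q$ is constant on every disc of radius $\rho$. For $|c|\rho\geqslant1$, we conclude by \ref{disc} and \ref{fubini}.
\end{proof}

\section{Ramification at the generic point of the special fiber}

\subsection{}\label{gauss}
Let $\fU$ be a chart with non-empty special fiber. Let $K$ be the completed residue field of the Gauss point of $U$, that is, of the point above the generic point of $X$. Let $C'$ be the completion of an algebraic closure of $K$, $x\in\fU(\cO')$ the tautological point, and $\Delta=x+D^d$. A function on $\fU$ with non-zero reduction has absolute value $1$ on $\Delta$. Hence $\Delta\to U$ factors through $\spa(K,\cO_K)$. A continuous representation $M$ of the Galois group $G_K$ on a finite dimensional $\Lambda$-vector space thus defines a local system on $\Delta$, still denoted by $M$.

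The polydiscs $x+B(|\pi^r|)^d$ are tubular neighborhoods in the sense of Abbes and Saito. The next statement is a relative form of results of \cite{as1,as2,sa3}; for $d=1$, compare with the isogenies computed in (\cite{hu} \S7--9). We prove it because $K$ is not discretely valued.

\begin{proposition}\label{structure}
There is a decomposition $M=\bigoplus_{r\geqslant0}M^{(r)}$ such that $M^{(0)}$ is constant on $\Delta$, and such that the following holds for $r>0$. There exist non-zero vectors $\omega_1,\dots,\omega_m\in k'^d$, permuted by $G_K$, such that for every geometric point $x'$ of $\Delta$,
\begin{equation}\label{shape}
M^{(r)}|_{x'+B(|\pi^r|)^d}\simeq\bigoplus_i\sL\big(\pi^{-r}\omega_i\cdot(t-t(x'))\big).
\end{equation}
Here the $\omega_i$ are lifted arbitrarily to $\cO'^d$.
\end{proposition}

\begin{proof}
We first show that $\Delta$ is homogeneous. Let $x'$ be a point with values in $(C'',C''^+)$, and $j:C'\to C''$ the structural embedding. The point $x'$ defines an embedding $K\to C''$ with the same reduction as $j|_K$. Since $G_K$ surjects onto the automorphism group of the residue extension, this embedding extends to $j':C'\to C''$ with the same reduction as $j$. Then $j'(\cO')\subseteq C''^+$. The polydisc of radius $|\pi^r|$ around $x'$, with its sheaf $M$, is the base change by $j'$ of the one around $x$. It is therefore enough to prove \eqref{shape} for $x'=x$.

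Let $G$ be the finite image of $G_K$ in $\mathrm{GL}(M)$. Let $G^r\subseteq G$ be the monodromy group of $M$ on $x+B(|\pi^r|)^d$, based at $x$. It is normal, because $G_K$ acts on this pointed polydisc over $K$. It lies in the inertia group, because unramified extensions of $K$ split over $\Delta$. The value group of $K$ is divisible, so $G^r$ is a $p$-group. The $G^r$ decrease, and they are trivial for large $r$. We have $G^r=G^{r-\varepsilon}$ for small $\varepsilon$, since idempotents of a covering of a closed polydisc extend to a slightly larger polydisc. Put $G^{r+}=G^{r+\varepsilon}$ for small $\varepsilon$. As $p$ is invertible in $\Lambda$, the representation $M$ is the direct sum of $M^{(0)}=M^{G^{0+}}$ and of the $M^{(r)}=M^{G^{r+}}/M^{G^r}$.

Let $r>0$. The sheaf $M^{(r)}$ is constant on the residue class of $x$ in $x+B(|\pi^r|)^d$, hence on every residue class by homogeneity. Consider the Galois covering of this polydisc defined by $M^{(r)}$. Formal fibers are connected \cite{bo}, so its group acts freely on its canonical reduction. Hence $M^{(r)}$ comes from a local system $\overline M$ on $\A^d_{k'}$. By homogeneity again, $\overline M$ is isomorphic to all its translates.

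The Fourier transform of $\overline M$ is then isomorphic to its twist by $\sL_\psi(a\cdot\xi)$ for every $a\in k'^d$. Suppose that one of its cohomology sheaves restricts to a non-zero local system $N$ on a connected smooth curve. All the $\sL_\psi(a\cdot\xi)$ embed in $N\ot N^\vee$ on this curve. This is impossible, since they form infinitely many isomorphism classes there. So the Fourier transform has finite support, and $\overline M\simeq\bigoplus_i\sL_\psi(\omega_i\cdot h)$. The $\omega_i$ are non-zero because $M^{(r)}$ has no $G^r$-invariants. They are permuted by $G_K$ because the polydisc and its sheaf are defined over $K$.
\end{proof}

\subsection{}
We denote by $\Sigma_r(M)$ the cycle on $T^*X$ whose components dominate $X$ and whose geometric generic fiber is $\sum_i[\omega_i\cdot\dr t]$. Let $M^i$ be the stalk of $\mathscr H^i(\sF)$ at the Gauss point. We put
\begin{equation*}
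\Sigma_r(\sF)=\sum_i(-1)^i\Sigma_r(M^i),\qquad n_r(\sF)=\sum_i(-1)^i\dim(M^i)^{(r)}.
\end{equation*}
They do not depend on the chart, since a change of coordinates acts on the reduction of $x+B(|\pi^r|)^d$ by its Jacobian matrix.

\section{The singular set of slope $r$}

\subsection{}
In this section and the next one, we fix a chart $\fU$ and a real number $r>0$, and we put $c=\pi^{-r}$. Let $C'$ be an extension of $C$. We say that a point of $T^*\fU_k(k')$ is {\em regular} if
\begin{equation*}
\Gc\big(x+D^d,\sF\ot\sL(-c\,\xi\cdot t)\big)=0
\end{equation*}
for every extension $C''$ of $C'$ and every lifting $(x,\xi)\in\fU(\cO'')\times\cO''^d$ of this point.

\begin{lemma}\label{small}
Let $|c|^{-1}<\rho<1$, $x\in\fU(C'^+)$ and $\xi\in\cO'^d$. If $(\bar x,\bar\xi)$ is regular, then
\begin{equation}\label{box}
\Gc\big(x+B(\rho)^d,\sF\ot\sL(-c\,\xi\cdot t)\big)=0.
\end{equation}
\end{lemma}

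\begin{proof}
Embed $x+D^d$ in $\A^d$ by $t$, and extend $\sF\ot\sL(-c\,\xi\cdot t)$ by zero. For $\eta$ in $B(1/\rho)^d$, the vectors $\xi+\eta/c$ and $\xi$ have the same reduction. So the hypothesis of \ref{inversion} holds, by regularity and \ref{facts}(c).
\end{proof}

\begin{proposition}\label{constructible}
Let $|c|^{-1}<\rho<1$. A point of $T^*\fU_k(k')$ is regular if and only if \eqref{box} holds for all its liftings over $\cO'$. There is a constructible subset $S^\circ_r$ of $T^*\fU_k$ such that, for every $C'$, the set of non-regular $k'$-points is $S^\circ_r(k')$.
\end{proposition}

\begin{proof}
The map $(x,h)\mapsto(x,x+h)$ identifies $U\times B(\rho)^d$ with a quasi-compact open subset of $U\times U$. By \ref{facts}(a), the locus $W\subseteq U\times B^d$ where \eqref{box} fails is constructible. It is a Boolean combination of rational subsets, and these can be defined by algebraic functions. By elimination of quantifiers for algebraically closed valued fields with their residue fields (\cite{hhm} 2.1.1), there is a constructible set $S_r^\circ$ such that $S_r^\circ(k')$ is the reduction of $W(C')$ for every $C'$.

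A point of $S^\circ_r(k')$ is not regular, by \ref{small}. Let $(x,\xi)$ be a lifting over $C''$ of a point outside $S^\circ_r(k')$. Then $W$ has no $C''$-point on $(x+D^d)\times\{\xi\}$, hence no point there by \ref{facts}(b). The point is regular by \ref{fubini}.
\end{proof}

We denote by $S_r=S_r(\sF)$ the closure of $S_r^\circ$. Its formation commutes with extensions of $C$, with restriction to smaller charts and with linear changes of $t$.

\begin{theorem}\label{dimension}
The dimension of $S_r$ is at most $d$.
\end{theorem}

\begin{proof}
Suppose that $S_r$ has a component $W$ of dimension $>d$. Let $Z$ be the closure of its image in $\fU_k$, and $e=\dim Z$. Write $t=(u,y)\in\A^e\times\A^{d-e}$, and write covectors as $\eta\cdot\dr u+\xi\cdot\dr y$. The generic fiber of $W\to Z$ has dimension $>d-e$. After a general linear change of $t$, we may therefore assume that $u:Z\to\A^e$ and $(u,\xi):W\to\A^d$ are dominant.

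We use the notation of \ref{gauss} for the affine space with coordinates $(u,\xi)$. So $K$ is the field of its Gauss point, and $\Delta=\Delta_u\times\Delta_\xi$ is the residue polydisc of its geometric generic point $(\bar u,\bar\xi)$. The set $Z(k')$ has finitely many points above $\bar u$. For one of them, say $\bar x$, there are infinitely many $\bar\eta\in k'^e$ such that $(\bar x,\bar\eta,\bar\xi)$ is not regular. We show that this is impossible.

Let $U_K$ be the fiber of $(u,\xi):U\times B^{d-e}\to B^d$ at the Gauss point, and $T\subseteq U_K$ the open tube of $Z$. The complex
\begin{equation*}
\sG=\Gc\big(T_{C'},\sF\ot\sL(-c\,\xi\cdot y)\big)
\end{equation*}
is a bounded complex of continuous $G_K$-modules. Its cohomology is finite dimensional. Indeed, $T_{C'}$ is a finite disjoint union of open polydiscs. The cohomology of the closed polydiscs that exhaust them has bounded dimension, by \ref{facts}(a) applied to the radii $|a|$ for $|\pi|\leqslant|a|\leqslant1$.

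The pull-back of $T$ to $\Delta$ is the disjoint union of the products with $\Delta_\xi$ of the residue polydiscs of the points of $Z(k')$ above $\bar u$. By base change, for a lifting $(x,\eta,\xi)$ of $(\bar x,\bar\eta,\bar\xi)$, the complex $\Gc(x+D^d,\sF\ot\sL(-c\,\eta\cdot u-c\,\xi\cdot y))$ is a direct summand of $\Gc(\Delta_u\times\{\xi\},\sG\ot\sL(-c\,\eta\cdot u))$. So it suffices to prove that, for each cohomology group $M$ of $\sG$, each slope $r'$ and all $\bar\eta$ outside a finite set,
\begin{equation}\label{partial}
\Gc\big(\Delta_u\times\{\xi\},M^{(r')}\ot\sL(-c\,\eta\cdot u)\big)=0
\end{equation}
for all liftings $\eta$ and $\xi$. We use \ref{structure}, \ref{disc} and \ref{fubini}.

If $r'<r$, then $M^{(r')}$ is constant on polydiscs of radius $|\pi^r|$, and \eqref{partial} holds for $\bar\eta\ne0$. If $r'=r$, it holds when $\bar\eta$ differs from the $u$-components of the $\omega_i$. Assume that $r'>r$. The sheaf $\sL(-c\,h\cdot y)$ is constant for $h\in B(|\pi^{r'}|)^{d-e}$. Hence $M$ is constant on polydiscs of radius $|\pi^{r'}|$ in the variable $\xi$. The $\xi$-components of the $\omega_i$ of slope $r'$ are therefore zero, so their $u$-components are not. Since $\sL(-c\,\eta\cdot u)$ is constant on polydiscs of this radius, \eqref{partial} holds for every $\bar\eta$.
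\end{proof}

\section{The characteristic cycle of slope $r$}

\subsection{}\label{critical}
Let $\spa(C',C'^+)$ be a geometric point, $g$ a function on $\fU_{\cO'}$ and $\sK=\sF\ot\sL(-cg)$. We call a geometric point $x$ of $U$ over this base {\em critical} if $\dr\bar g(\bar x)\in S_r$.

Choose $\rho$ with $|c|^{-1}<\rho<|c|^{-1/2}$. On $x+B(\rho)^d$, the function $cg$ differs from its affine part by a function with values in $D$. If $x$ is not critical, \ref{small} gives $\Gc(x+B(\rho)^d,\sK)=0$. By \ref{fubini}, we get
\begin{equation}\label{nonstationary}
\Gc(T,\sK)=0
\end{equation}
for every locally closed $D^d$-stable subset $T$ of $U$ without critical points.

Let $C'^+=\cO'$, and let $\bar x$ be a closed point which is isolated in $(\dr\bar g)^{-1}(S_r)$ or does not belong to it. Applying \eqref{nonstationary} to $E_x-(x+D^d)$, we obtain
\begin{equation}\label{stalk}
\Psi_{\bar x}\sK=\Gc(x+D^d,\sK).
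\end{equation}
We denote by $N(g,\bar x)$ the Euler characteristic of this complex. By \eqref{nonstationary}, $\Psi\sK$ vanishes outside $(\dr\bar g)^{-1}(S_r)$. If $\sF$ is perverse, $\Psi\sK$ is perverse and punctual near $\bar x$, so $N(g,\bar x)\geqslant0$.

\begin{proposition}\label{localization}
Assume that the closure $\Gamma$ in $\fU_V$ of $(\dr\bar g)^{-1}(S_r)\subseteq\fU_{k'}$ has finite closed fiber. Then $\Gamma(V)$ is a finite set of isolated points of $(\dr\bar g)^{-1}(S_r)$, and over $\spa(C',C'^+)$ we have
\begin{equation*}
\chi_c(U,\sK)=\sum_{y\in\Gamma(V)}N(g,y).
\end{equation*}
\end{proposition}

\begin{proof}
A critical point gives a point of $\Gamma$ with values in a valuation ring dominating $V$. This point lies in the open locus where $\Gamma$ is quasi-finite over $V$. Hence it is one of the finitely many isolated points of $\Gamma_{k'}$, and it belongs to $\Gamma(V)$. Lift the elements of $\Gamma(V)$ to points $x_i\in\fU(C'^+)$. By \eqref{nonstationary}, $\Gc(U,\sK)$ is the direct sum of the $\Gc(x_i+D^d,\sK)$. We conclude by \ref{facts}(c) and \eqref{stalk}.
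\end{proof}

\subsection{}\label{existence}
{\em Proof of \ref{main}}(i). Take $P$ as in \ref{test}, for $S=S_r$. Let $C'$ be the completed algebraic closure of the field of the Gauss point of $P$, and $G$ the universal function on $\fU_{\cO'}$. The set $(\dr\bar G)^{-1}(S_r)$ is finite. Each of its points $y$ lies on exactly one $Z_i$, and then $\dim S_i=d$. The points on a given $Z_i$ are conjugate under automorphisms of $C'$ that fix $G$. Hence
\begin{equation*}
m_i=N(G,y)/(S_i,\dr\bar G)_y
\end{equation*}
depends only on $i$. We put $\cc_r(\sF)=\sum_im_i[S_i]$. It is effective if $\sF$ is perverse (\ref{critical}).

Let $g=g_z$ with $z\in P(\cO)$, and let $x$ be an isolated point of $(\dr\bar g)^{-1}(S_r)$. Shrink $\fU$ so that $x$ is the only point of this set. On the unit polydisc of $P$, the function
\begin{equation*}
\varphi(z')=\chi_c\big(U,\sF\ot\sL(-cg_{z'})\big)
\end{equation*}
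is constructible. On the open residue polydisc of $z$, it is invariant under generization by \ref{localization}. So it is locally constant there, and equal to $N(g,x)$. By \ref{facts}(b), it has the same value on the constructible set $E_z$, whose $C$-points lie in this open polydisc.

Choose a valuation ring $V$ of $k'$ that dominates the local ring of $P_k$ at $\bar z$. It defines a point of $E_z$. Evaluating $\varphi$ at this point, we get from \ref{localization} and \eqref{conservation}
\begin{equation*}
N(g,x)=\sum_{y\in\Gamma(V)}N(G,y)=\sum_{y\in\Gamma(V)}(\cc_r(\sF),\dr\bar G)_y=(\cc_r(\sF),\dr\bar g)_x .
\end{equation*}
This is \eqref{milnor} for the functions in $P$. Test pairs show that the cycle is unchanged if we enlarge $P$, shrink the chart or extend $C$. So \eqref{milnor} holds for all functions, and over every extension of $C$.

Test pairs for the union of two closed subsets of dimension $\leqslant d$ give the uniqueness in \ref{main}(i). The cycles of different charts therefore glue. We take for $S$ the union of the closures of the sets $S_r$ of finitely many charts covering $X$.

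\section{Variation with the slope}

\subsection{}\label{annulus}
Let $A$ be an annulus $|\pi^{\varepsilon_0}|\leqslant|a|\leqslant1$. The constructible subsets $|\pi^\varepsilon|<|a|<1$ intersect in a single point $a_0$, of rank two. At $a_0$, the coordinate $a$ is a unit of $\cO'$, and $V$ is a valuation ring of $\overline{k(\bar a)}$ centered at $\bar a=0$. By compactness, a constructible function on $A$ has the same value at $a_0$ and at $a=\pi^\varepsilon$ for small $\varepsilon>0$. Likewise, let $Q$ be quasi-compact. A constructible subset of $Q\times A$ with empty fiber at $a_0$ has empty fiber at $\pi^\varepsilon$ for small $\varepsilon>0$.

For a closed subset $T$ of $T^*\fU_k$, we denote by $Q_T$ the quasi-compact open subset of $U\times B^d$ formed by the points that specialize outside $T$.

\subsection{}\label{wall}
{\em Proof of \ref{main}}(iii). We work on a chart. Let $c=\pi^{-r}$, $\sigma=\pm1$, $0<\varepsilon_0<r$ and $|\pi^{r-\varepsilon_0}|<\rho<1$. Over the ring $V$ of $a_0$, put
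\begin{equation*}
T=\spe(\bar a^{-\sigma}S_r),\qquad Z=\spe(\bar a^{-\sigma}\cc_r(\sF)).
\end{equation*}
We have to prove that $\cc_{r-\sigma\varepsilon}(\sF)=Z$ for small $\varepsilon$.

Consider the constructible set of the points $(x,\xi,a)\in Q_T\times A$ such that
\begin{equation*}
\Gc\big(x+B(\rho)^d,\sF\ot\sL(-ca^\sigma\xi\cdot t)\big)\ne0.
\end{equation*}
For such a point above $a_0$, we would have $(\bar x,\bar a^\sigma\bar\xi)\in S_r$ by \ref{small}, so $(x,\xi)$ would specialize into $T$. The fiber at $a_0$ is thus empty. By \ref{annulus} and \ref{constructible}, $S_{r-\sigma\varepsilon}\subseteq T$ for small $\varepsilon$.

Let $(g,x)$ be a test pair for $T$, and shrink $\fU$ so that $(\dr\bar g)^{-1}(T)=\{x\}$. The function $a\mapsto\chi_c(U,\sF\ot\sL(-ca^\sigma g))$ is constructible. By \ref{localization} and \eqref{milnor}, its value at $\pi^\varepsilon$ is $(\cc_{r-\sigma\varepsilon}(\sF),\dr\bar g)_x$. Its value at $a_0$ is the sum of the $(\cc_r(\sF),\bar a^\sigma\dr\bar g)_y$ over the $V$-points $y$ through $x$, which is $(Z,\dr\bar g)_x$ by \eqref{conservation}. Since finitely many test pairs suffice, the assertion follows.

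\begin{lemma}\label{phase}
Let $x\in\fU(C'^+)$, let $g$ be a function on $\fU_{C'^+}$, and let $a$ be an element of the maximal ideal of $C'^+$ which is a unit of $\cO'$. Put $I=\Gc(E_x,\sF\ot\sL(-g/a))$.
\begin{itemize}
\item[(i)] If $\bar g:\fU_V\to\A^1_V$ is universally locally acyclic relatively to $\Psi\sF$ near the closed point of $x$, then $I=0$.
\item[(ii)] Assume that the base is $a_0$, that $g$ and $x$ are defined over $\cO$, and that $\bar x$ is an isolated characteristic point of $\bar g$ for $\Psi\sF$. Then $\chi(I)=-\dimtot\Phi_{\bar x}(\Psi\sF,\bar g)$, where $\Phi$ denotes the vanishing cycles.
\end{itemize}
\end{lemma}

\begin{proof}
Let $R$ be the strict henselization of $\fU_{C'^+}$ at the closed point of $x$. By \ref{facts}(d), $I$ is the cohomology of $R\ot C'$ with coefficients in $\sF\ot\sL(-g/a)$. The ideal $\m'R$ is also an ideal of $R\ot\cO'$, and both pairs are henselian. The sheaf $\sL(-g/a)$ extends to a local system on $R\ot\cO'$ (\ref{L}). Since the cohomology of a henselian pair is that of its closed subscheme \cite{ga}, we get
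\begin{equation*}
I=R\Gamma\big(R\ot k',\Psi\sF\ot\sL_\psi(-\bar g/\bar a)\big).
\end{equation*}

Let $\sN$ be the direct image of $\Psi\sF$ by the morphism of strict localizations induced by $\bar g:\fU_V\to\A^1_V$. By the projection formula, $I$ is the stalk of the nearby cycles over $V$ of $\sN\ot\sL_\psi(-s/\bar a)$. In case (i), $\sN$ is constant, and this stalk vanishes (\cite{la2} 1.3.1.2).

In case (ii), the formation of $\sN$ commutes with base change (\cite{or} 6.1). So $\sN$ comes from a constructible complex on the henselization of $\A^1_k$ at $\bar g(\bar x)$, whose vanishing cycles are $\Phi_{\bar x}(\Psi\sF,\bar g)$. A punctual sheaf on this trait contributes its dimension to $\chi(I)$. A sheaf extended by zero from the generic point contributes the opposite of the rank of its local Fourier transform, and this rank is its total dimension (\cite{la2} 2.4.3).
\end{proof}

\begin{proposition}\label{zero}
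For small $r>0$, we have $\cc_r(\sF)=\cc(\Psi\sF)$.
\end{proposition}

\begin{proof}
We work on a chart. Let $T$ be the union of the singular support $\SSp(\Psi\sF)$ and of the zero section. Outside $T$, the morphism
\begin{equation}\label{linear}
\fU_k\times\A^d\to\A^1\times\A^d,\qquad(x,\xi)\mapsto(\xi\cdot t(x),\xi)
\end{equation}
is transversal to the singular support of the pull-back of $\Psi\sF$, hence universally locally acyclic. By \ref{phase}(i), the complex $\Gc(E_x,\sF\ot\sL(-\xi\cdot t/a))$ vanishes on the fiber of $Q_T\times A$ at $a_0$. So it vanishes on the fiber at $\pi^r$ for small $r$. Applying \ref{inversion} to $Rt_!(\Lambda_{E_x}\ot\sF)\ot\sL(-\pi^{-r}\xi\cdot t)$, we obtain \eqref{box} for the points of $Q_T(C)$. Hence $S_r\subseteq T$.

Let $(g,x)$ be a test pair for $T$. The constructible function $a\mapsto\chi_c(E_x,\sF\ot\sL(-g/a))$ takes the value $(\cc_r(\sF),\dr\bar g)_x$ at $\pi^r$. At $a_0$, it takes the value $(\cc(\Psi\sF),\dr\bar g)_x$, by \ref{phase}(ii) and Saito's Milnor formula (\cite{sa1} 5.9).
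\end{proof}

\subsection{}\label{horizontal}
{\em Proof of \ref{main}}(ii). For the constant sheaf on $\A^d$, every $S_r$ is contained in the zero section (\ref{disc}). By \ref{wall} and \ref{zero}, $\cc_r(\Lambda)$ is $(-1)^d$ times the zero section. The K\"unneth formula gives $S_r(\sF\boxtimes\Lambda)\subseteq S_r(\sF)\times S_r(\Lambda)$ on $\fU\times\A^d$. Applied to sums of test functions, it gives $\cc_r(\sF\boxtimes\Lambda)=\cc_r(\sF)\times\cc_r(\Lambda)$.

Let $x\in\fU(\cO')$ be as in \ref{gauss}, $h=t-t(x)$, $c=\pi^{-r}$ and $\zeta\in\cO'^d$. Denote by $y$ the coordinates of $\A^d$. The fiber of $S_r$ at $\bar x$ is finite (\ref{dimension}), so \eqref{milnor} applies to the function $y\cdot h$ at $(\bar x,\bar\zeta)$. Its right hand side is $(-1)^d$ times the multiplicity of $\bar\zeta$ in the geometric generic fiber of $\cc_r(\sF)$. Its left hand side is
\begin{equation*}
\chi_c\big((x+D^d)\times(\zeta+D^d),\sF\ot\sL(-c\,y\cdot h)\big).
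\end{equation*}

Put $H=x+B(|\pi^r|)^d$. By \ref{disc}, the cohomology of $\sL(-c\,y\cdot h)$ in the variable $y$ is $\sL(-c\,\zeta\cdot h)[-2d]$ on the closure of $H$, and zero elsewhere. This closure is proper, and local systems have the same cohomology on it and on $H$. By Poincar\'e duality, the left hand side is therefore
\begin{equation*}
\sum_i(-1)^i\chi_c\big(H,(M^i)^\vee\ot\sL(c\,\zeta\cdot h)\big).
\end{equation*}
We compute it by \ref{structure}, \ref{disc} and \ref{fubini}. A part of slope $>r$ contributes zero. The part of slope $r$ contributes the number of its forms equal to $\bar\zeta$. A part of slope $<r$ contributes its rank if $\bar\zeta=0$, and zero otherwise.

\begin{lemma}\label{large}
Let $T\subseteq T^*\fU_k$ be the specialization of the union of $\SSp(\sF)$ and of the zero section. For large $r$, we have $S_r\subseteq T$, and $\cc_r(\sF)$ is conical and independent of $r$.
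\end{lemma}

\begin{proof}
Consider the morphism
\begin{equation*}
\alpha:Q_T\times B(|\pi|)^d\to Q_T\times B,\qquad(x,\xi,h)\mapsto(x,\xi,\xi\cdot h).
\end{equation*}
Through $(x,\xi,h)\mapsto(x+h,\xi)$, it is an open part of a base change of the morphism \eqref{linear} for $\fU_C$. Since $(x+h,\xi)\in Q_T$, the complex $\sF(x+h)$ is universally locally acyclic for $\alpha$. Its image by $R\alpha_!$ is perfect-constructible (\ref{facts}(a)). By \ref{riemann}, for large $r$, \eqref{box} holds on $Q_T$ with $\rho=|\pi|$. Hence $S_r\subseteq T$. The components of $T$ are conical and of dimension $\leqslant d$, so the last assertion follows from \ref{wall}.
\end{proof}

\subsection{}\label{local terms}
Let $Y$ be a smooth separated $C$-scheme of finite type, $\sK\in D^b_c(Y,\Lambda)$, and $g:Y\to\A^1$ a morphism which is universally locally acyclic outside a finite set $Y_0$. Let $\Omega$ be a quasi-compact open subset of the analytification of $Y$. If $\Omega$ does not meet $Y_0$, then $\Gc(\Omega,\sK\ot\sL(-\pi^{-r}g))=0$ for large $r$, by \ref{facts}(a) and \ref{riemann}. In general, Mayer-Vietoris gives
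\begin{equation}\label{sum}
\chi_c\big(\Omega,\sK\ot\sL(-\pi^{-r}g)\big)=\sum_{y\in\Omega\cap Y_0}\nu_y(\sK,g)
\end{equation}
for large $r$. Here $\nu_y(\sK,g)$ is the left hand side for a small closed polydisc around $y$. We regard it as a germ of function of $r$ at infinity, and it does not depend on the polydisc.

\begin{lemma}\label{line}
For $\sK\in D^b_c(\A^1_C,\Lambda)$ and $y\in\A^1(C)$, we have $\nu_y(\sK,\mathrm{id})=-\dimtot\Phi_y(\sK,\mathrm{id})$.
\end{lemma}

\begin{proof}
We may assume that $y=0$. The difference $\delta$ of the two sides depends only on the restriction of $\sK$ to the henselization at $0$. It is additive, and it vanishes on punctual sheaves. We regard it as an additive function of a representation of the local Galois group, extended by zero.

Let $\sK$ be a local system on $\PP^1_C-\{0,1,\infty\}$, extended by zero, and take $\fX=\PP^1_{\cO}$. For large $r$, by \ref{large}, \ref{horizontal} and \eqref{sum}, we have
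\begin{equation*}
\cc_r(\sK)-\spe\,\cc(\sK)=\delta_0[T_0^*X]+\delta_1[T_1^*X]+\delta_\infty[T_\infty^*X],
\end{equation*}
where the $\delta_y$ are computed in the coordinates $t$, $t-1$ and $1/t$. A cycle is rationally equivalent to its two limits. By \ref{wall}, the intersection number of $\cc_r(\sK)$ with the zero section is thus independent of $r$. By \ref{zero} and the Grothendieck-Ogg-Shafarevich formula, it equals $\chi(X,\Psi\sK)=\chi(\PP^1_C,\sK)$, which is also the intersection number of $\spe\,\cc(\sK)$. Hence $\delta_0+\delta_1+\delta_\infty=0$.

Taking for $\sK$ products of Kummer sheaves, we see that $\delta$ defines a homomorphism on the group of tame characters. This group is torsion, so $\delta$ vanishes on it, and hence on all tame representations. This suffices if $C$ has characteristic $0$. In characteristic $p$, every local representation extends to a local system on $\mathbb G_m$ which is tame at infinity (\cite{kz} 1.4.1), and the relation gives $\delta_0=0$.
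\end{proof}

\begin{proposition}\label{infinity}
For large $r$, we have $\cc_r(\sF)=\spe\,\cc(\sF)$.
\end{proposition}

\begin{proof}
Let $(g,x)$ be a test pair for the set $T$ of \ref{large}, and shrink $\fU$ so that $(\dr\bar g)^{-1}(T)=\{x\}$. Choose a closed immersion $\fU\to\A^N_{\cO}$, and extend $\sF$ by zero to $\PP^N_C$. Consider a general pencil $f_0/f_1$ of hypersurfaces of large degree. On the blow-up of its base locus, it has only isolated characteristic points, at most one in each fiber (\cite{sy} 2.3). Residue classes are Zariski dense. So we may choose $f_0$ and $f_1$ over $\cO$, in such a way that $\bar f_1=1$ on $\A^N_k$ and $\bar f_0=\bar g$ on $\fU_k$. We replace $g$ by $f_0/f_1$.

Let $\sK$ be the direct image of $\sF$ on $\PP^1$ by the pencil, and let $y\in U$ be a characteristic point. Apply \eqref{sum} to the inverse image of a small disc around $g(y)$. By proper base change and \ref{line}, we get
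\begin{equation*}
\nu_y(\sF,g)=\nu_{g(y)}(\sK,\mathrm{id})=-\dimtot\Phi_y(\sF,g)=(\cc(\sF),\dr g)_y .
\end{equation*}
All these points $y$ specialize to $x$. By \ref{localization}, \eqref{sum} and \eqref{conservation}, we have, for large $r$,
\begin{equation*}
(\cc_r(\sF),\dr\bar g)_x=\chi_c\big(U,\sF\ot\sL(-\pi^{-r}g)\big)=(\spe\,\cc(\sF),\dr\bar g)_x .\qedhere
\end{equation*}
\end{proof}

With \ref{zero}, this proves \ref{main}(iv), and the proof of \ref{main} is complete.

\section{Formulas for nearby cycles}

\begin{theorem}\label{formula}
The cycle $\cc_r(\sF)$ is conical for all but finitely many $r>0$, and
\begin{equation*}
\cc(\Psi\sF)=\spe\,\cc(\sF)+\sum_{r>0}(\limi-\limo)\,\cc_r(\sF).
\end{equation*}
\end{theorem}

\begin{proof}
The two limits of a cycle are conical. By \ref{main}(iii) and (iv), the set of the $r$ for which $\cc_r(\sF)$ is not conical is contained in a compact interval of $\R_{>0}$ and has no accumulation point. So it is finite, and $\cc_r(\sF)$ is locally constant outside it. The sum telescopes.
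\end{proof}

\begin{corollary}\label{isolated}
Assume that $\sF$ is a locally constant sheaf. Let $Z\subseteq X$ be the intersection of the zero section with the union of the supports of the $\Sigma_r(\sF)$.
\begin{itemize}
\item[(i)] On $X-Z$, the complex $\Psi\sF$ is a locally constant sheaf of rank $n_0(\sF)$.
\item[(ii)] If $d\geqslant2$ and $x$ is an isolated point of $Z$, then
\begin{equation*}
\sum_i(-1)^i\dim\Psi^i_x(\sF)=n_0(\sF)+(-1)^d\sum_{r>0}(\Sigma_r(\sF),T^*_XX)_x .
\end{equation*}
\end{itemize}
\end{corollary}

\begin{proof}
The cycles $C_r=(-1)^d\cc_r(\sF)$ are effective. We first work over $X-Z$. We show that every $C_r$ is finite over $X-Z$, by descending induction over the finitely many jumps. For large $r$, the cycle $C_r$ is a multiple of the zero section. Suppose that $\limo C_r$ is a multiple of the zero section. If a component $W$ of $C_r$ were not finite, its closure in the projective completion of the cotangent bundle would meet the hyperplane at infinity. The support of $\limo W$ would contain the corresponding lines, which contradicts effectivity. So the components of $C_r$ are finite, and hence dominant. By \ref{main}(ii), $C_r$ is the sum of $\Sigma_r(\sF)$ and of a multiple of the zero section. Since $\Sigma_r(\sF)$ does not meet the zero section, $\limi\Sigma_r(\sF)=0$. Thus $\limi C_r$ is a multiple of the zero section, and the induction continues.

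We obtain $\cc(\Psi\sF[d])=n_0(\sF)[T^*_XX]$ over $X-Z$. The complex $\Psi\sF[d]$ is perverse, so its singular support is the support of this cycle (\cite{sa1} 5.14). This proves (i).

For (ii), we shrink $X$ so that $Z=\{x\}$. The only possible non-dominant component of $C_r$ is $T_x^*X$, which is conical. The coordinates of the forms $\omega$ are integral over $X-\{x\}$. They are integral over $X$, since $X$ is normal and $d\geqslant2$. So $\Sigma_r(\sF)$ is finite over $X$, and $\limo\Sigma_r(\sF)=n_r(\sF)[T^*_XX]$. The cycle $\limi\Sigma_r(\sF)$ is a multiple of $[T_x^*X]$. By \eqref{conservation} for $g=0$, its coefficient is $\mu_r=(\Sigma_r(\sF),T^*_XX)_x$. Now \ref{formula} gives
\begin{equation*}
\cc(\Psi\sF)=(-1)^d\Big(n_0(\sF)[T^*_XX]+\sum_{r>0}\mu_r[T_x^*X]\Big).
\end{equation*}
By purity, the local system of (i) extends to $X$. In the Grothendieck group, $\Psi\sF$ is the sum of this extension and of $\chi(\Psi_x\sF)-n_0(\sF)$ times the punctual sheaf at $x$. We conclude by comparing the coefficients of $[T_x^*X]$.
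\end{proof}

\begin{remark}\label{curves}
Let $d=1$, and let $\sF$ be the extension by zero of a local system. A component of $\cc_r(\sF)$ that does not dominate $X$ is a fiber, so it is conical. Let $\omega_1,\dots,\omega_m$ be the forms of all positive slopes. If a divisor of $T^*X$ has the equation $\sum_{i=0}^nb_i\xi^i=0$, with $b_0b_n\ne0$, its limits at $\infty$ and at $0$ have the equations $b_0=0$ and $b_n\xi^n=0$. Hence the coefficient of $[T^*_xX]$ in $\sum_r(\limi-\limo)\Sigma_r(\sF)$ is $\ord_x(\omega_1\ot\cdots\ot\omega_m)$. Let $\overline\sF$ be the generic stalk of $\Psi\sF$. Taking the coefficient of $[T_x^*X]$ in \ref{formula}, we find
\begin{equation*}
\dim\Psi^0_x(\sF)-\dim\Psi^1_x(\sF)=-\ord_x(\omega_1\ot\cdots\ot\omega_m)+\dimtot_x(\overline\sF)-\sum_y\dimtot_y(\sF),
\end{equation*}
where $y$ runs over the removed points that specialize to $x$. This is the Deligne-Kato formula for a smooth relative curve, in the form given in \cite{hu}.
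\end{remark}

\begin{remark}\label{example}
When $Z$ has positive dimension, the cycles $\Sigma_r(\sF)$ do not determine $\cc(\Psi\sF)$. Assume that $C$ has characteristic $p>2$, and let $(u,y)$ be the coordinates of $\fX=\A^2_{\cO}$. The sheaves $\sF_1=\sL(\pi^{-2}y^2)$ and $\sF_2=\sL(\pi^{-2}y^2+\pi^{-1}u)$ both have slope $2$ and form $2y\,\dr y$. By the K\"unneth formula, $\Psi\sF_1$ has rank one along the line $y=0$, whereas $\Psi\sF_2=0$. The difference is carried by $\cc_1(\sF_2)$, which is the translate by $\dr u$ of the conormal bundle of this line.
\end{remark}

\end{document}
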